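\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}

\def\R{{\mathbb{R}}}
\def\e{\varepsilon}
\def\k{\kappa}
\def\w{\omega}
\def\hat{\widehat}
\def\tilde{\widetilde}
\def\l{\langle}
\def\r{\rangle}
\def\AA{{\mathcal A}}
\def\DD{{\mathcal D}}
\def\EE{{\mathcal E}}
\def\HH{{\mathcal H}}
\def\KK{{\mathcal K}}
\def\LL{{\mathcal L}}
\def\NN{{\mathcal N}}
\def\RR{{\mathcal R}}
\def\Sol{{\mathcal S}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}{Convention}
\numberwithin{equation}{section}

\begin{document}

\title[Soliton resolution with warm ions]{Soliton resolution for the Zakharov system with warm ions}
\author{Claude}
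\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove soliton resolution for the Zakharov system with kinetic ions at any temperature $T>0$. This system is conservative and time reversible, and the classical Zakharov system is its cold limit. In dimensions $d\le3$, with no assumption of smallness, symmetry or localization, every solution that is bounded in the energy space splits into decoupled standing waves and a remainder tending to zero in $L^4$. In one dimension this covers all finite energy solutions. In three dimensions, a bounded solution without solitons scatters, and a bounded radial solution is asymptotic in $H^s$, $s<1$, to a free wave plus at most one fixed standing wave. No spectral hypothesis is needed.
\end{abstract}

\maketitle

\section{Introduction}
This paper describes the long time behavior of large solutions of the Zakharov system with warm ions:
\begin{equation}
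\label{ZT}
\tag{Z$_T$}
\left\{
\begin{array}{l}
i\partial_t u+\Delta u=nu\,,\qquad n=\displaystyle\int_{\R^d}h\,d\mu(v)\,,
\\[1em]
\partial_t h+v\cdot\nabla_x h+\dfrac1T\,v\cdot\nabla_x\big(n+|u|^2\big)=0\,.
\end{array}
\right.
\end{equation}
Here $x,v\in\R^d$ with $d\le3$, the function $u(t,x)$ is complex, $h(t,x,v)$ is real, $T>0$ is the ion temperature, and $d\mu=(2\pi T)^{-d/2}e^{-|v|^2/2T}dv$. The data $(u_0,h_0)$ belong to the energy space $X=H^1\times\HH$, where $\HH=L^2(dx\,d\mu)$. The flow conserves
\[
M=\|u\|_{L^2}^2\,,\qquad E=\int_{\R^d}\Big(|\nabla u|^2+n|u|^2+\frac12n^2\Big)dx+\frac T2\|h\|_\HH^2\,.
\]
We call a solution \emph{bounded} if it exists for all $t\ge0$ and $\|(u,h)(t)\|_X\le B$ for some $B$.

Set $\k=1/(1+T)$, and let $\Sol$ be the set of nonzero complex $Q\in H^1$ such that
\begin{equation}\label{Q}
-\Delta Q+\w Q=\k|Q|^2Q\qquad\text{for some }\w>0\,.
\end{equation}
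Each $Q\in\Sol$ gives a standing wave $u=e^{i\w t}Q$, $h=n=-\k|Q|^2$. The set $\Sol$ is invariant under translations and phase rotations. We prove the following two theorems.

\begin{theorem}\label{main1}
Let $d\le3$ and let $(u,h)$ be a bounded solution of \eqref{ZT}. For every $t$ there are $J(t)\ge0$ and $Q_1(t),\dots,Q_{J(t)}(t)\in\Sol$, with $\sum_j\|Q_j(t)\|_{H^1}^2\le B^2$, such that as $t\to\infty$
\begin{equation}\label{res}
\Big\|u(t)-\sum_{j}Q_j(t)\Big\|_{L^4}+\sum_{j\ne l}\|Q_j(t)Q_l(t)\|_{L^1}\to0\,.
\end{equation}
Moreover, for every $S>0$,
\begin{equation}\label{static}
\sup_{|s|\le S}\big\||u(t+s)|^2-|u(t)|^2\big\|_{L^2}+\big\|n(t)+\k|u(t)|^2\big\|_{L^2}\to0\,.
\end{equation}
If $d=1$, every solution is bounded. If $d=2,3$, then $J(t)\lesssim B^2$.
\end{theorem}

In three dimensions we also describe the remainder. A solution is \emph{radial} if $u_0(Ox)=u_0(x)$ and $h_0(Ox,Ov)=h_0(x,v)$ for all orthogonal matrices $O$.

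\begin{theorem}\label{main2}
Let $d=3$ and let $(u,h)$ be a bounded solution of \eqref{ZT}.

{\rm(i)} Either $\liminf_{t\to\infty}\|u(t)\|_{L^4}>0$, or the solution scatters: there is $u_+\in H^1$ such that, for all $s<1$,
\[
\|u(t)-e^{it\Delta}u_+\|_{H^s}+\|n(t)\|_{L^2}\to0\,.
\]

{\rm(ii)} If the solution is radial and does not scatter, there are $u_+\in H^1$, a real radial $Q\in\Sol$ with frequency $\w$, and a $C^1$ function $\gamma$ with $\dot\gamma(t)\to\w$, such that, for all $s<1$,
\begin{equation}\label{strong}
\|u(t)-e^{i\gamma(t)}Q-e^{it\Delta}u_+\|_{H^s}+\|n(t)+\k Q^2\|_{L^2}\to0\,.
\end{equation}
\end{theorem}

Let $Q_0$ be the positive radial solution of \eqref{Q} with $\w=1$, and let $y_0=\|Q_0\|_{L^2}\|\nabla Q_0\|_{L^2}$. For arbitrary data below the ground state we obtain:

\begin{corollary}\label{cor}
If $d=3$, $ME<y_0^2/3$ and $\|u_0\|_{L^2}\|\nabla u_0\|_{L^2}<y_0$, then the solution is bounded and scatters. If $d=2$ and $M<\|Q_0\|_{L^2}^2$, then the solution is bounded and $\|u(t)\|_{L^4}+\|n(t)\|_{L^2}\to0$.
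\end{corollary}

In \eqref{ZT}, $u$ is the envelope of the Langmuir wave and $(1+h)\,d\mu$ is the distribution of the ions. The second equation is the linearized Vlasov equation, with the force $-\nabla(n+|u|^2)$ transmitted by the electrons. This kinetic description of the ion response is classical in the physics of Langmuir turbulence \cite{Zakharov,ZMR}. Its first two moments give
\[
\Box n=\Delta|u|^2+\sum_{j,l}\partial_j\partial_l\Pi_{jl}\,,\qquad \Pi_{jl}=\int v_jv_l\,h\,d\mu\,,\qquad\|\Pi\|_{L^2}\le C_d\,T\|h\|_\HH\,.
\]
The quantity that enters the energy is $T\|h\|_\HH^2$. When it stays bounded, $\Pi$ is of size $\sqrt T$, and in the cold limit one recovers the classical system
\begin{equation}\label{Z}\tag{Z}
i\partial_tu+\Delta u=nu\,,\qquad\Box n=\Delta|u|^2\,.
\end{equation}

Our starting point is the work of Hani, Pusateri and Shatah \cite{HPS}, who proved scattering for small, smooth and localized solutions of \eqref{Z} in three dimensions. Guo and Nakanishi \cite{GN} treated small radial data in the energy space, and Guo, Lee, Nakanishi and Wang \cite{GLNW} replaced symmetry by angular regularity. Large radial solutions have been classified below the ground state \cite{GNW} and slightly above it \cite{GN2}. In four dimensions, Candy and Nakanishi \cite{CN} proved scattering below the ground state without symmetry. Finite time collapse in three dimensions was established by Yin \cite{Yin} and Liu \cite{Liu}, so a boundedness hypothesis is natural. The description of global solutions of arbitrary size, which lies beyond these results, is the soliton resolution problem.

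Soliton resolution is known for some energy critical wave equations under symmetry \cite{DKM,JL}, for the equivariant self-dual Chern--Simons--Schr\"odinger equation \cite{KKO}, and for damped Klein--Gordon equations \cite{BRS,CMY}. For focusing Schr\"odinger equations with power nonlinearity, Tao \cite{Tao1,Tao2} separated bounded solutions into radiation and a weakly bound part, without identifying the latter with solitons. For the one dimensional cubic equation the analogue of Theorem \ref{main1} is false, because of the bound multisolitons of \cite{ZS}.

The closest work in method is that of Komech, Spohn and Kunze \cite{KSK} and Komech and Komech \cite{KK}, on fields coupled to a particle or to a point oscillator. From them we take two ideas: finiteness of the radiated energy constrains the limiting trajectories, and a bounded time spectrum can then be reduced to a single frequency. A related conservative Schr\"odinger model, coupled to a vibrating medium, was studied by Goudon and Vivion \cite{GV}, who proved orbital stability of its ground states.

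The results have three limitations. They hold for every $T>0$, but the proof uses $T>0$ in an essential way, and we do not prove soliton resolution for \eqref{Z} itself. Without symmetry we do not prove that the profiles $Q_j(t)$ converge. In Theorem \ref{main2} we do not reach the endpoint $s=1$.

\section{Preliminary setup and outline of the proof}
We write $\rho=|u|^2$ and $\varphi=n+\rho$, and extend these functions and $n$ by zero to $t<0$. A hat denotes the Fourier transform in $x$. A tilde denotes the transform in $(t,x)$, or in the only variable of a function on $\R$. Mixed norms $L^pL^q$ are taken in $t$ and $x$, in this order. Implicit constants may depend on $T$ and $B$.

Duhamel's formula for the ions reads
\begin{equation}\label{duh}
\hat h(t,\xi,v)=e^{-itv\cdot\xi}\hat h_0(\xi,v)-\frac{iv\cdot\xi}{T}\int_0^te^{-i(t-s)v\cdot\xi}\hat\varphi(s,\xi)\,ds\,.
\end{equation}
Integrating against $\mu$, we obtain the Volterra equation
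\begin{equation}\label{volt}
n=N-K\varphi\,,\qquad\hat N(t,\xi)=1_{t\ge0}\int e^{-itv\cdot\xi}\hat h_0\,d\mu\,.
\end{equation}
Here $K$ acts at frequency $\xi$ by convolution in time with $|\xi|k(|\xi|s)$, where $k(s)=1_{s\ge0}\,se^{-Ts^2/2}$. We solve \eqref{volt} by the usual arguments of Penrose \cite{Penrose} and of velocity averaging \cite{GLPS}.

\begin{lemma}\label{response}
There is a function $r$ supported in $[0,\infty)$ such that
\[
|r(s)|\lesssim\l s\r^{-2}\,,\qquad\int r=\k\,,\qquad|\tilde r(z)-\k|\lesssim\min(|z|,1)\quad(z\in\R)\,,
\]
with the following property. Let $\RR$ be the convolution in time with $|\xi|r(|\xi|s)$, that is, the multiplier $\tilde r(\tau/|\xi|)$. Then
\begin{equation}\label{n}
n=n_L-\RR\rho\,,
\end{equation}
where $n_L$ depends only on $h_0$. Moreover
\[
\|N\|_{L^2\dot H^{1/2}}+\|n_L\|_{L^2\dot H^{1/2}}\lesssim\|h_0\|_\HH\,,\qquad\lim_{t\to\infty}\|n_L(t)\|_{L^2}=0\,.
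\]
\end{lemma}

\begin{proof}
Let $\mu_1$ be the one dimensional Maxwellian. For $\Im z<0$,
\[
\tilde k(z)=\frac1T\int\frac{w^2}{w^2-z^2}\,d\mu_1(w)\,.
\]
This is non-real if $z^2$ is non-real, and positive if $z^2<0$. For real $z$ we have $\Im\tilde k(z)=-\sqrt{\pi/2}\,T^{-3/2}ze^{-z^2/2T}$, and $\tilde k(0)=1/T$. Two integrations by parts show that $\tilde k$ and each of its derivatives are $O(\l z\r^{-2})$ in $\Im z\le0$. Hence $1+\tilde k$ is bounded away from zero in this half plane, and $\tilde r:=\tilde k/(1+\tilde k)$ obeys the same bounds as $\tilde k$. This gives the properties of $r$, and \eqref{volt} gives \eqref{n} with $n_L=(1-\RR)N$.

Fix $\xi\ne0$ and let $m(\xi)=\|\hat h_0(\xi,\cdot)\|_{L^2(\mu)}$. Integrating first in the components of $v$ orthogonal to $\xi$, we have $\hat N=\int e^{-it|\xi|w}g(w)\,d\mu_1(w)$ for $t\ge0$, with $\|g\|_{L^2(\mu_1)}\le m(\xi)$. Therefore
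\[
|\hat N|\le m(\xi)\,,\qquad\lim_{t\to\infty}\hat N=0\,,\qquad\int|\hat N|^2dt\lesssim m(\xi)^2/|\xi|\,.
\]
Convolution with $|\xi|r(|\xi|s)$ preserves these three properties up to constants. We conclude by integrating in $\xi$ and using dominated convergence.
\end{proof}

For the cold system the symbol of $\RR$ is $(1-\tau^2/|\xi|^2)^{-1}$, and energy is exchanged with the ions only on the cone $|\tau|=|\xi|$. The analysis of \cite{HPS} shows that the resulting resonances are harmless for small data. For $T>0$, every $(\tau,\xi)$ with $\xi\ne0$ is resonant with the ions that satisfy $v\cdot\xi=-\tau$. We take advantage of these resonances, in three steps.

\subsubsection{Dissipation}
Any oscillation of $\rho$ transfers energy to the resonant ions, and only a finite amount is available. This gives an $L^2_{t,x}$ bound for $\partial_t\rho$ on compact sets of frequencies with $\xi\ne0$, and then \eqref{static}. See section \ref{secdiss}.

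\subsubsection{Asymptotic profiles}
By \eqref{static}, every limit of translates of $u$ solves a linear Schr\"odinger equation with a static potential, and has a static modulus. In section \ref{secprofile} we show that such a solution has a single frequency. Theorem \ref{main1} follows.

\subsubsection{Space-time estimates}
In the radial case we subtract from $u$ an eigenfunction of $-\Delta+V(t)$, where $V$ is a time average of $n$ (section \ref{secdec}). The remainder $\e$ beats against the soliton, and the ions detect this beat. The dissipation estimate therefore controls the local norm of $\e$, up to a small multiple of its Strichartz norm. This replaces the usual hypotheses on internal modes, threshold resonances and the Fermi golden rule. The estimates are closed in section \ref{secscat}.

\section{Norms and bounds}
The energy can be written in the two forms
\begin{align}
\label{E1}
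E&=\|\nabla u\|_{L^2}^2+\frac T2\|h\|_\HH^2+\frac12\|\varphi\|_{L^2}^2-\frac12\|u\|_{L^4}^4
\\
\label{E2}
&=\|\nabla u\|_{L^2}^2-\frac\k2\|u\|_{L^4}^4+\frac1{2\k}\|n+\k\rho\|_{L^2}^2+\frac T2\|h-n\|_\HH^2\,.
\end{align}
The Cauchy problem is treated by the standard energy method of \cite[Chapter 3]{Cazenave}.

\begin{proposition}\label{cauchy}
For $(u_0,h_0)\in X$ there is a unique maximal solution in $C([0,t_*);X)$. It conserves $M$ and $E$, and $t_*=\infty$ if its norm stays bounded. If $d=1$, every solution is bounded.
\end{proposition}

\begin{proof}
Consider first weakly continuous $X$-valued solutions on a compact interval. They satisfy $\partial_tu\in L^\infty H^{-1}$. Hence $M$ is conserved and, by interpolation,
\begin{equation}\label{holder}
\|u(t)-u(s)\|_{L^4}\le C|t-s|^{1/8}\,,
\end{equation}
where $C$ depends only on the bound in $X$.

Let $u,u'$ be two such solutions with the same data, and let $q=8/d$. On $[0,t]$ with $t\le1$, \eqref{n} gives $\|n-n'\|_{L^2L^2}\lesssim\|u-u'\|_{L^2L^4}$. By Strichartz's estimates,
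\[
\|u-u'\|_{L^qL^4}\lesssim t^{1/8}\|nu-n'u'\|_{L^2L^{4/3}}\lesssim t^{1/8}\|u-u'\|_{L^qL^4}\,.
\]
Together with \eqref{duh}, this proves uniqueness.

For existence, let $P_R$ be the sharp projection on $|\xi|\le R$. Replace $nu$ by $P_R(nu)$, and the data by $P_Ru_0$ and $1_{|v|\le R}P_Rh_0$. All frequencies then stay below $2R$, the system is solved by contraction, and differentiation shows that it conserves $M$ and $E$. By \eqref{E1} and \eqref{holder}, these solutions are bounded in $X$, uniformly in $R$, for a time that depends only on $\|(u_0,h_0)\|_X$.

A subsequence converges weakly to a weakly continuous solution. By conservation of mass, $u(t)$ converges strongly in $L^2$, hence in $L^4$. Thus $E(t)\le E(0)$ by \eqref{E1}. The symmetry $(u,h)\mapsto(\bar u(-t,x),h(-t,x,-v))$ and uniqueness give equality. Strong continuity then follows from \eqref{E1} and \eqref{holder}.

If $d=1$, then $\|u\|_{L^4}^4\lesssim M^{3/2}\|\nabla u\|_{L^2}$, and \eqref{E1} bounds the norm.
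\end{proof}

Any nonzero $H^1$ solution of the equation in \eqref{Q}, with $\w\in\R$, satisfies the Pohozaev identities
\begin{equation}\label{poho}
\|\nabla Q\|_{L^2}^2=\frac d4\,\k\|Q\|_{L^4}^4\,,\qquad\w\|Q\|_{L^2}^2=\frac{4-d}4\,\k\|Q\|_{L^4}^4\,.
\end{equation}
In particular $\w>0$. For $d=2,3$, the function $Q_0$ is an optimizer of the inequality $\|f\|_{L^4}^4\le C\|f\|_{L^2}^{4-d}\|\nabla f\|_{L^2}^d$, see \cite{Weinstein}. Hence every $Q\in\Sol$ satisfies
\begin{equation}\label{gap}
\|Q\|_{L^2}\ge\|Q_0\|_{L^2}\quad(d=2)\,,\qquad\|Q\|_{L^2}\|\nabla Q\|_{L^2}\ge y_0\quad(d=3)\,.
\end{equation}

\begin{remark}[Linear estimates]
Let $d=3$ and $(i\partial_t+\Delta)g=F$ for $t\ge t_0$. We use the endpoint Strichartz estimate \cite{KT}
\begin{equation}\label{strich}
\|g\|_{L^\infty L^2\cap L^2L^6}\lesssim\|g(t_0)\|_{L^2}+\|F\|_{L^2L^{6/5}}\,.
\end{equation}
It implies that $e^{-it\Delta}g(t)$ converges in $L^2$ if $F\in L^2([t_0,\infty);L^{6/5})$. When $g(t_0)=0$ we also use the local smoothing estimate \cite{KPV}
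\begin{equation}\label{smooth}
\|\l x\r^{-2}\nabla g\|_{L^2L^2}\lesssim\|\l x\r^2F\|_{L^2L^2}\,.
\end{equation}
\end{remark}

\begin{convention}
From now on $(u,h)$ is a bounded solution.
\end{convention}

\section{Dissipation estimate for the ion component}\label{secdiss}
For $\Lambda\ge1$, let $U_\Lambda=\{(\tau,\xi):|\tau|\le\Lambda\,,\ \Lambda^{-1}\le|\xi|\le\Lambda\}$.

\begin{proposition}\label{diss}
Let $\rho_1=1_{[0,t_1]}\rho$. Then
\[
\iint_{U_\Lambda}\tau^2|\tilde{\rho_1}(\tau,\xi)|^2\,d\tau d\xi\le C_\Lambda\,,
\]
where $C_\Lambda$ does not depend on $t_1$.
\end{proposition}

\begin{proof}
Let $\varphi_1=1_{[0,t_1]}\varphi$. By \eqref{duh},
\[
\frac{|v\cdot\xi|}T\,|\tilde{\varphi_1}(-v\cdot\xi,\xi)|\le|\hat h(t_1,\xi,v)|+|\hat h_0(\xi,v)|\,.
\]
Under $\mu$, the variable $\tau=-v\cdot\xi$ is Gaussian with variance $T|\xi|^2$. Squaring and integrating gives
\[
\iint\frac{\tau^2}{|\xi|}\,e^{-\tau^2/(2T|\xi|^2)}\,|\tilde{\varphi_1}(\tau,\xi)|^2\,d\tau d\xi\lesssim1\,.
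\]
This is the desired bound for $\varphi_1$. By \eqref{volt},
\[
\rho_1=(1+K)\varphi_1-1_{[0,t_1]}N-1_{t>t_1}K\varphi_1\,.
\]
The symbol of $K$ is bounded, and $N\in L^2\dot H^{1/2}$. For $\Lambda^{-1}\le|\xi|\le\Lambda$ the kernel of $K$ is at most $C_\Lambda e^{-s}$. At these frequencies the last term therefore has $L^2L^2$ norm at most $C_\Lambda\|\varphi\|_{L^\infty L^2}$.
\end{proof}

\begin{proposition}\label{prostatic}
The convergence \eqref{static} holds.
\end{proposition}

\begin{proof}
Take any $t_k\to\infty$ and $x_k\in\R^d$. By \eqref{holder} and Rellich's theorem, along a subsequence
\begin{equation}\label{limit}
u(t_k+t,x_k+x)\to u^*(t,x)\quad\text{in }C_{loc}(\R;L^4_{loc})\,,
\end{equation}
and weakly in $H^1$ for each $t$.

Let $\chi=\chi_1(t)\chi_2(x)$ be a Schwartz function whose Fourier transform has compact support in $\{\xi\ne0\}$. Proposition \ref{diss} and Fatou's lemma give $\chi*\partial_t\rho\in L^2(\R^{1+d})$. The translates of this function by $(t_k,x_k)$ thus tend weakly to zero. They also converge, pointwise and boundedly, to $\chi*\partial_t|u^*|^2$, which must therefore vanish. Since $|u^*|^2\in L^\infty L^2$ and such $\chi_2$ are dense in $L^2$, we get $\partial_t|u^*|^2=0$.

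The sequences were arbitrary. Hence $g=\rho(t+s)-\rho(t)$ tends to zero in $L^2(C)$, uniformly in $|s|\le S$ and in the unit cube $C$. Summing over a lattice of cubes, and using $\|\rho\|_{L^2(C)}\lesssim\|u\|_{H^1(C)}^2$, we obtain
\[
\|g\|_{L^2}^2\le\sup_C\|g\|_{L^2(C)}\sum_C\|g\|_{L^2(C)}\lesssim\sup_C\|g\|_{L^2(C)}\to0\,.
\]
This handles the first term in \eqref{static}.

For the second term, write $n+\k\rho=n_L+(\k-\RR)\rho$. Let $P_j$ be the sharp projection on $2^j\le|\xi|<2^{j+1}$. By Lemma \ref{response},
\[
\|P_j(\k-\RR)\rho(t)\|_{L^2}\lesssim\int_0^\infty2^j\l2^js\r^{-2}\|P_j(\rho(t-s)-\rho(t))\|_{L^2}\,ds\,.
\]
For each $j$ this tends to zero. It is also $O(\min(2^{jd/2},2^{-j/2}))$, because $\rho$ is bounded in $L^1$ and $\nabla\rho$ in $L^{3/2}$. We sum in $j$ and use $\|n_L(t)\|_{L^2}\to0$.
\end{proof}

\section{Asymptotic profiles}\label{secprofile}
In this section we identify the limits in \eqref{limit}.

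\begin{proposition}\label{profile}
Every limit $u^*$ in \eqref{limit} is either zero or of the form $e^{i\w t}Q$, where $Q\in\Sol$ has frequency $\w$.
\end{proposition}

\begin{proof}
Let $Q=u^*(0)$ and assume $u^*\ne0$. By Proposition \ref{prostatic}, $|u^*(t)|=|Q|$ for all $t$, and $i\partial_tu^*=Hu^*$ with $H=-\Delta-\k|Q|^2$. The potential lies in $L^1\cap L^3$. So $H$ is self-adjoint on $H^2$, and $u^*(t)=e^{-itH}Q$.

Since $|u^*|$ is static, $\sup_t\|u^*(t)\|_{L^2(|x|>R)}\to0$ as $R\to\infty$. By Ruelle's theorem \cite{Ruelle}, this property characterizes the pure point subspace of $H$. A Schr\"odinger operator with potential in $L^{(d+1)/2}$ has no positive eigenvalue. This is classical for $d=1$, and is the theorem of Koch and Tataru \cite{KoT} for $d\ge2$. Hence the spectral measure of $Q$ is pure point and has compact support.

It follows that $z\mapsto e^{-izH}Q$ is entire of exponential type with values in $H^2$, a space of bounded continuous functions. Fix $x$ and set $f(z)=(e^{-izH}Q)(x)$. The identity $f(z)\overline{f(\bar z)}=|Q(x)|^2$ holds for real $z$, hence for all $z$. If $Q(x)=0$, then $f=0$. Otherwise $f$ has no zeros, and Hadamard's theorem gives $f(z)=Q(x)e^{i\w(x)z}$ with $\w(x)$ real.

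By the mean ergodic theorem in $H^2$, the component of $Q$ in the eigenspace of $\lambda$ is
\[
Q_\lambda(x)=\lim_{S\to\infty}\frac1S\int_0^Se^{i\lambda t}f(t)\,dt=Q(x)\,1_{\w(x)=-\lambda}\,.
\]
The open sets $\{Q_\lambda\ne0\}$ are therefore disjoint. The potential is bounded, since $Q\in H^2$. By unique continuation, an eigenfunction cannot vanish on a nonempty open set. So exactly one $Q_\lambda$ is nonzero. Thus $HQ=-\w Q$, and $\w>0$ by \eqref{poho}.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Let $\mathbf d(t)$ be the infimum of the left side of \eqref{res} over all finite families in $\Sol$ with $\sum_j\|Q_j\|_{H^1}^2\le B^2$. Take any $t_k\to\infty$, and apply to $u(t_k)$ the profile decomposition in $H^1$ \cite{HK}. Along a subsequence, it provides weak limits $Q_j$ of $u(t_k,\cdot+x_{j,k})$ such that $|x_{j,k}-x_{l,k}|\to\infty$ for $j\ne l$, $\sum_j\|Q_j\|_{H^1}^2\le B^2$, and
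\[
\lim_{J\to\infty}\limsup_{k\to\infty}\Big\|u(t_k)-\sum_{j\le J}Q_j(\cdot-x_{j,k})\Big\|_{L^4}=0\,.
\]
By Proposition \ref{profile}, each nonzero $Q_j$ is in $\Sol$. For fixed $J$ the products of distinct translated profiles tend to zero in $L^1$. Hence $\mathbf d(t_k)\to0$ along the subsequence. It follows that $\mathbf d(t)\to0$, which is \eqref{res}. The remaining assertions follow from Propositions \ref{cauchy} and \ref{prostatic} and from \eqref{gap}. \qed

\subsection{Proof of Theorem \ref{main2}(i)}
By \eqref{poho} and \eqref{gap}, there is $c>0$ such that $\|Q\|_{L^4}\ge c$ for all $Q\in\Sol$ with $\|Q\|_{H^1}\le B$. The profile decomposition shows that the limit points of $\|u(t)\|_{L^4}$ lie in $\{0\}\cup[c,\infty)$. They form an interval. So either $\liminf\|u(t)\|_{L^4}\ge c$, or $\|u(t)\|_{L^4}\to0$.

In the second case $\|u(t)\|_{L^3}\to0$, and $\|n(t)\|_{L^2}\to0$ by \eqref{static}. On $[t_0,t_1]$ we have
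\[
n=n_L-\RR(1_{[0,t_0]}\rho)-\RR(1_{[t_0,t_1]}\rho)\,.
\]
Since $n_L\in L^2L^3$ and $\RR$ is bounded on $L^2L^2$, on this interval
\[
\|nu\|_{L^2L^{6/5}}\le C(t_0)+C\|u\|_{L^\infty L^3}^2\|u\|_{L^2L^6}\,.
\]
For $t_0$ large, \eqref{strich} bounds $\|u\|_{L^2L^6}$ and $\|nu\|_{L^2L^{6/5}}$ uniformly in $t_1$. Thus $e^{-it\Delta}u(t)$ converges in $L^2$. It is bounded in $H^1$, so it converges in $H^s$ for all $s<1$. \qed

\subsection{Proof of Corollary \ref{cor}}
Let $d=3$ and $y(t)=\|u\|_{L^2}\|\nabla u\|_{L^2}$. By \eqref{E2}, \eqref{poho} and the sharp Gagliardo--Nirenberg inequality,
\[
ME\ge y^2-\frac{2y^3}{3y_0}\,.
\]
The right side equals $y_0^2/3$ at $y=y_0$. By continuity $\sup_ty(t)<y_0$, and the solution is bounded by \eqref{E1}. If $d=2$, boundedness follows from $E\ge(1-M/\|Q_0\|_{L^2}^2)\|\nabla u\|_{L^2}^2$. In both cases \eqref{gap} excludes nonzero profiles, so $\|u(t)\|_{L^4}\to0$. We conclude by \eqref{static} and Theorem \ref{main2}(i). \qed

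\section{Decomposition of radial solutions}\label{secdec}

\begin{convention}
In the rest of the paper $d=3$, and the solution is radial and does not scatter. By uniqueness, $u(t)$ and $n(t)$ are radial.
\end{convention}

\subsection{Radial standing waves}
By uniqueness for the radial ODE, a radial $Q\in\Sol$ has $Q(0)\ne0$ and is real up to a constant phase. Let $\KK$ be the set of pairs $(Q,\w)$ solving \eqref{Q}, with $Q$ real and radial, $Q(0)>0$ and $\|Q\|_{H^1}\le B$. By \eqref{poho} and \eqref{gap}, $\w$ stays in a compact subset of $(0,\infty)$. Compactness of radial Sobolev embeddings and elliptic regularity show that $\KK$ is compact in $H^2\times(0,\infty)$.

\begin{lemma}\label{finite}
For each $m>0$, only finitely many elements of $\KK$ have $\|Q\|_{L^2}^2=m$.
\end{lemma}

\begin{proof}
Write $Q(x)=\sqrt\w\,P(\sqrt\w\,x)$. Then $m$ and $P$ determine $\w$, and $P$ ranges over a compact set of zeros of
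\[
\Phi(P)=P-\k(1-\Delta)^{-1}P^3
\]
in the space of real radial $H^2$ functions. It suffices to show that the zeros of $\Phi$ are isolated.

The map $\Phi$ is analytic, and $\Phi'(P)$ is a compact perturbation of the identity. By the radial ODE, its kernel has dimension at most one, and a nonzero element of the kernel does not vanish at the origin. If the kernel is trivial, $P$ is isolated. Otherwise, the Lyapunov--Schmidt reduction writes the nearby zeros as $\{P_s:g(s)=0\}$. Here $P_s$ is an analytic curve tangent to the kernel, and $g$ is a scalar analytic function.

If $P$ is not isolated, then $g\equiv0$. The $P_s$ are then non-isolated zeros, and their values at the origin cover a neighborhood of $P(0)$. They are critical points of the action, whose value at a critical point is $\frac14\|P_s\|_{H^1}^2$. So $\|P_s\|_{H^1}$ is constant. The set of non-isolated zeros with a given $H^1$ norm is therefore compact, and evaluation at the origin maps it onto an open subset of $\R$. This set must be empty.
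\end{proof}

Let $L_Q=-\Delta+\w-\k Q^2$. Every radial $H^1_{loc}$ solution of $L_Qy=0$ is smooth, and so is a multiple of $Q$. In particular $-\w$ is a simple isolated eigenvalue of $-\Delta-\k Q^2$ on radial functions.

\begin{lemma}\label{eigen}
There are $\delta,\delta_0>0$ such that the following holds with $W=e^{\delta\l x\r}$. Let $(Q,\w)\in\KK$, and let $V$ be real and radial with $\|V+\k Q^2\|_{L^2}$ small enough. Then $-\Delta+V$ has, on radial functions, exactly one eigenvalue $-\Omega$ within $\delta_0$ of $-\w$, and it is simple. Its normalized real eigenfunction $\psi$, with $\psi(0)>0$, satisfies
\[
\|WQ\|_{H^2}\lesssim1\,,\qquad|\Omega-\w|+\big\|W\big(\psi-Q/\|Q\|_{L^2}\big)\big\|_{H^2}\lesssim\|V+\k Q^2\|_{L^2}\,.
\]
If $V$ is a $C^1$ function of $t$ with values in $L^2$, then $\|W\dot\psi\|_{H^2}\lesssim\|\dot V\|_{L^2+L^3}$.
\end{lemma}

\begin{proof}
We use the conjugation argument of Combes and Thomas \cite{CT}. By compactness of $\KK$, we can choose $\delta_0$ so that the rest of the radial spectrum of $-\Delta-\k Q^2$ is at distance at least $2\delta_0$ from $-\w$. On the circle $|z+\w|=\delta_0$, its resolvent is uniformly bounded from $L^2$ to $H^2$.

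As maps from $H^2$ to $L^2$, the operator $W\Delta W^{-1}-\Delta$ has norm $O(\delta)$, and multiplication by $g$ has norm $O(\|g\|_{L^2})$. By a Neumann series, $W(-\Delta+V-z)^{-1}W^{-1}:L^2\to H^2$ is bounded on the circle, with Lipschitz dependence on $V\in L^2$. The first two estimates follow by integrating over the circle, which gives the rank one spectral projection $P$.

Finally $\dot\psi=\dot P\psi$. Differentiating the contour integral gives $\|W\dot\psi\|_{H^2}\lesssim\|\dot V\,W\psi\|_{L^2}$, and $W\psi$ is bounded in $L^6\cap L^\infty$.
\end{proof}

\subsection{The equation for the remainder}
For radial functions $\|u\|_{L^4(|x|>R)}^4\lesssim R^{-2}\|u\|_{H^1}^4$. So, when $x_k=0$, the convergence in \eqref{limit} holds in $C_{loc}(\R;L^4)$. By Propositions \ref{prostatic} and \ref{profile} and Theorem \ref{main2}(i), there are $(Q_t,\w_t)\in\KK$ and $\gamma_t\in\R$ such that
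\begin{equation}\label{close}
\sup_{|s|\le2}\Big(\|u(t+s)-e^{i(\gamma_t+\w_ts)}Q_t\|_{L^4}+\|n(t+s)+\k Q_t^2\|_{L^2}\Big)\to0\,.
\end{equation}
Define
\[
V(t)=\int_{t-1}^tn(s)\,ds\,,\qquad b=n-V\,,\qquad\beta(t)=\|b(t)\|_{L^2+L^3}+\|\dot V(t)\|_{L^2+L^3}\,.
\]
For large $t$, let $\Omega(t)$ and $\psi(t)$ be given by Lemma \ref{eigen}, applied to $V(t)$ and $Q_t$. An element of $\KK$ is determined by $Q^2$. So \eqref{close} and compactness give $\w_{t+s}-\w_t\to0$, uniformly for $|s|\le1$. Hence $\psi(t+s)$ can also be computed from $Q_t$, and $\psi$ is $C^1$.

With $\l f,g\r=\int f\bar g$, we decompose
\[
u=a\psi+\e\,,\qquad a=\l u,\psi\r\,,\qquad\l\e,\psi\r=0\,.
\]
Then $\e$ is bounded in $H^1$, and \eqref{close} gives, as $t\to\infty$,
\begin{equation}\label{small}
\|\e(t)\|_{L^3}+\beta(t)+\sup_{|s|\le1}\big\|W\big((a\psi)(t+s)-e^{i(\gamma_t+\w_ts)}Q_t\big)\big\|_{H^2}\to0\,.
\end{equation}
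From $i\partial_tu=(-\Delta+V)u+bu$ and $\l\psi,\dot\psi\r=0$ we obtain
\begin{align}
\label{eqa}
i\dot a&=-\Omega a+\nu\,,&\nu&=\l bu,\psi\r+i\l\e,\dot\psi\r\,,
\\
\label{eqe}
(i\partial_t+\Delta)\e&=n\e+f\,,&f&=ab\psi-\nu\psi-ia\dot\psi\,.
\end{align}
The density splits as
\[
\rho=\sigma+q+|\e|^2\,,\qquad\sigma=|a|^2\psi^2\,,\qquad q=2\Re(\bar a\e)\,\psi\,.
\]
Since $\partial_t|a|^2=2\Im(\bar a\nu)$, Lemma \ref{eigen} gives
\begin{equation}\label{fbound}
|\nu|+\|Wf\|_{L^2}+\|W\partial_t\sigma\|_{H^2}\lesssim\beta\,.
\end{equation}

\subsection{An observability inequality}
The next lemma says that a radial perturbation of a standing wave is detected by the oscillation of the density. We prove it by the compactness and uniqueness method of control theory \cite{BLR}. Time norms in its statement are taken over an interval $J$ of length one.

\begin{lemma}\label{obs}
For every $\theta>0$ there is $C_\theta$ such that, for all $(Q,\w)\in\KK$ and all radial $g$ for which the right side is finite,
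\begin{align*}
\|W^{-1}g\|_{L^2L^2}&\le\theta\big(\|g\|_{L^2L^6}+\|\l x\r^{-2}\nabla g\|_{L^2L^2}\big)
\\
&\quad+C_\theta\big(\|(i\partial_t-L_Q)g\|_{L^2L^2}+\|\l g,Q\r\|_{L^2(J)}\big)
\\
&\quad+C_\theta\big\|Q\Re\big(g(t)-g(s)\big)\big\|_{L^2(J\times J;L^2)}\,.
\end{align*}
\end{lemma}

\begin{proof}
If not, there are $(Q_k,\w_k)\to(Q,\w)$ in $\KK$ and $g_k$ with the following properties. The left side equals one, the first bracket is at most $1/\theta$, and the other three norms tend to zero.

Then $g_k$ is bounded in $L^2H^1_{loc}$, and $\partial_tg_k$ is bounded in $L^2H^{-1}_{loc}$. By the Aubin--Lions lemma and the bound in $L^2L^6$, a subsequence satisfies $W^{-1}g_k\to W^{-1}g$ in $L^2L^2$. The limit $g\ne0$ is radial and satisfies
\[
\partial_t\Re g=L_Q\Im g\,,\qquad\partial_t\Im g=-L_Q\Re g\,,\qquad\l g,Q\r=0\,.
\]
Moreover $Q\Re g$ does not depend on $t$. As $Q\ne0$ almost everywhere, $\partial_t\Re g=0$, and so $L_Q\Im g=0$. Hence $\Im g(t)$ is a multiple of $Q$, and it vanishes by orthogonality. Then $L_Q\Re g=0$, and $\Re g=0$ for the same reason. This is a contradiction.
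\end{proof}

\section{Space-time estimates for the Schr\"odinger component}\label{secscat}
For large integers $t_0$ and $t_1\ge t_0+3$, let $I=[t_0,t_1]$ and
\[
\AA=\|\e\|_{L^2(I;L^6)}\,,\qquad\LL=\|W^{-1}\e\|_{L^2(I;L^2)}\,,\qquad\DD=\|\beta\|_{L^2(I)}\,.
\]
These quantities are finite, and $\LL\lesssim\AA$. We set $\NN=\LL+\DD$.

\begin{proposition}\label{key}
If $t_0$ is large enough, then $\NN$ and $\|(i\partial_t+\Delta)\e\|_{L^2(I;L^{6/5})}$ are bounded uniformly in $t_1$.
\end{proposition}

\begin{convention}
The parameter $\Lambda\ge1$ will be chosen at the end. Implicit constants do not depend on $t_0,t_1,\Lambda$. We write $o(1)$ for a quantity that tends to zero as $t_0\to\infty$, uniformly in $t_1$ and $\Lambda$. We write $C_*$ for a constant that may depend on the solution, $t_0$ and $\Lambda$, but not on $t_1$. Norms of $\e$ and of the terms in its equation are taken over $I$.
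\end{convention}

\subsection{Estimate of $\AA$}
Let $\eta(t)$ be the piecewise linear cutoff that is supported in $I$ and equals one on $[t_0+1,t_1-1]$. With $\rho_1=1_{[0,t_1]}\rho$, we have
\begin{equation}\label{split}
\rho_1=\eta\sigma+\eta q+\eta|\e|^2+\rho_*\,,\qquad\|\rho_*\|_{L^2L^2}\le C_*\,.
\end{equation}
By \eqref{fbound},
\begin{equation}\label{sigma}
\|\partial_t(\eta\sigma)\|_{L^2(H^1\cap L^{6/5})}\lesssim\DD+1\,.
\end{equation}
Since $\RR$ is causal, $n=n_L-\RR\rho_1$ on $[0,t_1]$. Hence on $I$ we have $n=-\k\sigma+n_L+w$, where
\[
w=\k(1-\eta)\sigma+(\k-\RR)(\eta\sigma)-\RR\big(\eta q+\eta|\e|^2+\rho_*\big)\,.
\]
The symbol of $\k-\RR$ is $O(|\tau|/|\xi|)$, and $L^{6/5}\subset\dot H^{-1}$. So \eqref{sigma} gives $\|w\|_{L^2(I;L^2)}\lesssim\DD+\AA+C_*$.

We now write \eqref{eqe} as
\[
(i\partial_t+\Delta)\e=G+F\,,\qquad G=f-\k\sigma\e\,,\qquad F=(n_L+w)\e\,.
\]
By \eqref{fbound}, the bound $n_L\in L^2L^3$, and $\|\e\|_{L^\infty L^3}=o(1)$,
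\begin{equation}\label{GF}
\|WG\|_{L^2L^2}\lesssim\NN\,,\qquad\|F\|_{L^2L^{6/5}}\le o(1)(\AA+\DD)+C_*\,.
\end{equation}
Then \eqref{strich} gives
\begin{equation}\label{A}
\AA\lesssim\NN+C_*\,.
\end{equation}
Split $\e=\e_1+\e_2$, where $(i\partial_t+\Delta)\e_1=G$ and $\e_1(t_0)=0$. By \eqref{strich}, \eqref{smooth}, \eqref{GF} and \eqref{A},
\begin{align}
\label{e1}
\|\e_1\|_{L^2L^6}+\|\l x\r^{-2}\nabla\e_1\|_{L^2L^2}&\lesssim\NN\,,
\\
\label{e2}
\|\e_2\|_{L^2L^6}+\big\||\e|^2\big\|_{L^2L^2}&\le o(1)\NN+C_*\,.
\end{align}

\subsection{Estimate of $\DD$}
For functions on $\R\times\R^3$ we use the seminorm
\[
[g]=\big\|\min(|\tau|,1)\,\tilde g\big\|_{L^2}\,.
\]
It satisfies $\|g-g(\cdot-s)\|_{L^2L^2}\lesssim[g]$ for $|s|\le1$. Put
\[
\EE=\big(\Lambda^{-1/2}+o(1)\big)\NN+C_*\,.
\]
We claim that
\begin{equation}\label{D}
\DD+[\eta q]\lesssim\EE\,.
\end{equation}

We first show that $[\rho_1]\lesssim\EE$. By Proposition \ref{diss}, the region $U_\Lambda$ contributes at most $C_*$. Outside $U_\Lambda$ we use \eqref{split}, and write $q=q_1+q_2$ with $q_j=2\Re(\bar a\e_j)\psi$. By \eqref{e2}, the $L^2L^2$ norm of $\eta q_2+\eta|\e|^2+\rho_*$ is $O(\EE)$. Two terms remain.

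\subsubsection{The term $\eta\sigma$}
We have
\[
\min(|\tau|,1)\,|\tilde{\eta\sigma}|=\min(1,|\tau|^{-1})\,\big|\tilde{\partial_t(\eta\sigma)}\big|\,.
\]
By \eqref{sigma}, each of the regions $|\tau|>\Lambda$ and $|\xi|>\Lambda$ contributes $O(\Lambda^{-1}(\DD+1))$. By Bernstein's inequality, so does the region $|\xi|<\Lambda^{-1}$.

\subsubsection{The term $\eta q_1$}
We have
\begin{equation}\label{q1}
\|\eta q_1\|_{L^2(H^1\cap L^{3/2})}+\|\partial_t(\eta q_1)\|_{L^2H^{-1}}\lesssim\NN\,.
\end{equation}
The first norm is bounded by \eqref{e1}, since $W\psi$ is bounded in $H^2$. For the second, $W\partial_t(a\psi)$ is also bounded in $H^2$, and
\[
\psi\,\partial_t\e_1=i\nabla\cdot(\psi\nabla\e_1)-i\nabla\psi\cdot\nabla\e_1-i\psi G\,.
\]
The middle term is estimated in $L^{3/2}\subset H^{-1}$, using $\l x\r^2\nabla\psi\in L^6$.

The complement of $U_\Lambda$ is covered by the three regions
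\[
\{|\xi|<\Lambda^{-1}\}\,,\qquad\{|\xi|>\Lambda^{1/2}\}\,,\qquad\{|\tau|>\Lambda\,,\ |\xi|\le\Lambda^{1/2}\}\,.
\]
On them we use, in order, the $L^{3/2}$, $H^1$ and $H^{-1}$ bounds in \eqref{q1}. Each region contributes $O(\Lambda^{-1/2}\NN)$. This proves $[\rho_1]\lesssim\EE$.

Now $b(t)=\int_0^1(n(t)-n(t-s))\,ds$ and $\dot V(t)=n(t)-n(t-1)$. From $n=n_L-\RR\rho_1$ we deduce
\[
\DD\lesssim\|n_L\|_{L^2L^3}+[\rho_1]\lesssim\EE\,.
\]
By \eqref{sigma}, $[\eta\sigma]\lesssim\DD+1\lesssim\EE$. Then \eqref{split} and \eqref{e2} give $[\eta q]\lesssim\EE$, which completes the proof of \eqref{D}.

\subsection{Estimate of $\LL$}
Let $J_j=[j,j+1]$ for integers $t_0+1\le j\le t_1-2$. On $J_j$ set
\[
\Gamma_j(t)=\gamma_j+\w_j(t-j)\,,\qquad g_j=e^{-i\Gamma_j}\e_1\,,
\]
where $(Q_j,\w_j)$ and $\gamma_j$ come from \eqref{close} at time $j$. By \eqref{small}, $e^{-i\Gamma_j}a\psi-Q_j$ is $o(1)$ in $W^{-1}H^2$. We compute
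\[
(i\partial_t-L_{Q_j})g_j=e^{-i\Gamma_j}\big(f+\k(Q_j^2-\sigma)\e_1-\k\sigma\e_2\big)\,.
\]
Using also $\l\e,a\psi\r=0$ and the definition of $q$, we obtain for $t\in J_j$
\begin{multline*}
\|(i\partial_t-L_{Q_j})g_j\|_{L^2}+|\l g_j,Q_j\r|+\|2Q_j\Re g_j-q\|_{L^2}
\\
\lesssim\beta+o(1)\|\e_1\|_{L^6}+\|\e_2\|_{L^6}\,.
\end{multline*}
Since $\eta=1$ on these intervals,
\[
\sum_j\|q(t)-q(s)\|_{L^2(J_j\times J_j;L^2)}^2\lesssim[\eta q]^2\,.
\]
We apply Lemma \ref{obs} to each $g_j$, square, and sum in $j$. The first and last unit intervals of $I$ contribute $O(1)$ to $\LL$. By \eqref{e1}, \eqref{e2} and \eqref{D},
\[
\LL\lesssim\theta\NN+(1+C_\theta)\EE\,.
\]
Adding \eqref{D}, we arrive at
\[
\NN\le C\theta\NN+C(1+C_\theta)\Big(\big(\Lambda^{-1/2}+o(1)\big)\NN+C_*\Big)\,.
\]
We choose $\theta$ small, then $\Lambda$ large, and then $t_0$ large, so that the total coefficient of $\NN$ on the right is at most $1/2$. Thus $\NN$ is bounded uniformly in $t_1$. Together with \eqref{GF} and \eqref{A}, this proves Proposition \ref{key}. \qed

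\subsection{Proof of Theorem \ref{main2}(ii)}
By Proposition \ref{key}, $e^{-it\Delta}\e(t)$ converges in $L^2$ to some $u_+$. Since $\e$ is bounded in $H^1$, we have $u_+\in H^1$, and the convergence holds in $H^s$ for all $s<1$. Conservation of mass gives
\[
|a(t)|^2=M-\|\e(t)\|_{L^2}^2\to m:=M-\|u_+\|_{L^2}^2\,.
\]
By \eqref{small}, $\|Q_t\|_{L^2}^2\to m$. In particular $m>0$.

The curve $|a(t)|\psi(t)$ is continuous in $H^2$, and its distance to $Q_t$ tends to zero. Its limit set is therefore compact and connected, and consists of profiles in $\KK$ of mass $m$. By Lemma \ref{finite}, it is a single profile $Q$, with some frequency $\w$. Hence $\Omega(t)\to\w$.

Write $a=|a|e^{i\gamma}$ for large $t$. By \eqref{eqa}, \eqref{fbound} and \eqref{small}, $\dot\gamma=\Omega-\Re(\nu/a)\to\w$. Finally $a\psi-e^{i\gamma}Q\to0$ in $H^2$, and $n(t)+\k Q^2\to0$ in $L^2$ by \eqref{close}. This proves \eqref{strong}. \qed

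\end{document}
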